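\documentclass{amsart}
\usepackage{amssymb}
\usepackage{a4wide}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\def\eps{\varepsilon}
\def\la{\lambda}
\def\C{\mathbf{C}}
\def\Z{\mathbf{Z}}
\def\N{\mathbf{N}}
\def\Q{\mathbf{Q}}
\def\R{\mathbf{R}}
\def\K{\mathbf{K}}
\def\kk{\mathbf{k}}
\def\xx{\mathbf{x}}
\def\yy{\mathbf{y}}
\def\OO{\mathcal{O}}
\def\RR{\mathcal{R}}
\def\Sk{\mathrm{Sk}}


\begin{document}

\title{Ties and the integrality of colored HOMFLYPT invariants}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the integrality conjecture of Labastida, Mari\~no, Ooguri and Vafa for all links with arbitrary framings. We also prove the Hecke lifting conjecture and the congruence skein relations conjectured by Chen, Liu, Peng and Zhu. These results follow from a determination of the poles, at all roots of unity, of the connected HOMFLYPT invariants colored by power sums. The computation takes place in the M\"obius algebra of the partition lattice, which also appears in Marin's treatment of lattice extensions of Hecke algebras.
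\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Let $L=L_1\cup\dots\cup L_r$ be a framed oriented link in $S^3$, let $w_i$ be the self-linking number of $L_i$, and let $w(L)=\sum w_i$. We write $\{k\}=q^k-q^{-k}$ and $z=\{1\}$. The HOMFLYPT polynomial $\langle L\rangle$ is normalized as follows: $\langle L_+\rangle-\langle L_-\rangle=z\langle L_0\rangle$, a positive curl contributes a factor $a$, and a split unknot with zero framing contributes a factor $\delta=(a-a^{-1})/z$. Each component can be colored by a symmetric function. The colors given by the Schur function $s_\la$ and by the power sum $p_k$ are denoted $Q_\la$ and $P_k$.

This paper is about the generating series
$$
Z_L=\sum_{\la^1,\dots,\la^r}(-1)^{\sum w_i|\la^i|}\,\big\langle Q_{\la^1}(L_1)\cdots Q_{\la^r}(L_r)\big\rangle\, s_{\la^1}(\xx^1)\cdots s_{\la^r}(\xx^r)
$$
in $r$ sets of variables. Let $\psi_d$ be the substitution raising $q$, $a$ and all these variables to the power $d$. Define $f_L$ by $\log Z_L=\sum_{d\geq 1}\psi_d(f_L)/d$, and let $g_L$ be obtained from $f_L$ by the substitution $p_k(\xx^i)\mapsto p_k(\xx^i)/\{k\}$. The coefficients of $z^rg_L$ on products of Schur functions are the reformulated invariants $\hat f_{\la^1,\dots,\la^r}$ of \cite{LMV}. A priori they have poles at many roots of unity. Our main result is the following.

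\begin{theorem}\label{theo:lmov}
For every framed oriented link with $r$ components and all partitions $\la^1,\dots,\la^r$, we have $\hat f_{\la^1,\dots,\la^r}\in z^{r-2}\,\Z[z^2,a^{\pm1}]$.
\end{theorem}

This is the \emph{framed LMOV conjecture}. It was predicted from string theory by Ooguri and Vafa \cite{OV} and by Labastida, Mari\~no and Vafa \cite{LMV}, and extended to arbitrary framings by Mari\~no and Vafa \cite{MV}. The case where all the $w_i$ vanish is the main theorem of Liu and Peng \cite{LP}, which we do not use. To our knowledge the framed statement was only known in special cases, see for instance \cite{LZ} for the unknot and \cite{KRSS} for symmetric colors and certain knots.

Motivated by this conjecture, Chen, Liu, Peng and Zhu \cite{CLPZ} considered the polynomials
$$
\check Z_m(L)=\{m\}^r\,\langle P_m(L_1)\cdots P_m(L_r)\rangle\in\Z[z^2,a^{\pm1}].
$$
For $m$ prime they conjectured the congruences below. The first is their Hecke lifting conjecture, and the other two are their congruence skein relations. We call a crossing \emph{mixed} if it involves two different components, and we let $\Phi_m$ denote the $m$-th cyclotomic polynomial evaluated at $q^2$. For $m$ prime, $\Phi_m$ is $\{m\}/z$ up to a power of $q$.

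\begin{theorem}\label{theo:clpz}
Let $m\geq2$ and $\eta=(-1)^{m-1}$. The following hold in $\Z[q^{\pm1},a^{\pm1}]$.
\begin{enumerate}
\item For every framed oriented link, $\check Z_m(L)\equiv\eta^{w(L)}\psi_m\check Z_1(L)$ modulo $\Phi_m^2$.
\item At a self-crossing, $\check Z_m(L_+)-\check Z_m(L_-)\equiv\eta\,\check Z_m(L_0)$ modulo $\Phi_m^2$.
\item At a mixed crossing, $\check Z_m(L_+)-\check Z_m(L_-)\equiv\eta\, m\{m\}^2\check Z_m(L_0)$ modulo $z^2\Phi_m^4$.
\end{enumerate}
\end{theorem}

We use a M\"obius algebra, as in Marin's work \cite{MARIN} on lattice extensions of Hecke algebras. For the symmetric group these are the algebras of braids and ties of Aicardi and Juyumaya \cite{AJ}, whose structure was found by Espinoza and Ryom-Hansen \cite{ERH}. In a lattice extension, the deformation term of each Hecke relation is multiplied by an idempotent of a M\"obius algebra. Marin expands these idempotents on the primitive ones, after which each relation is either fully deformed or not deformed at all. We perform the same change of basis for colored links. We use it to express the \emph{connected invariants}
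$$
F_{\kk}(L)=\sum_{\pi}(-1)^{|\pi|-1}(|\pi|-1)!\prod_{B\in\pi}\Big\langle\prod_{i\in B}\phi_{k_i}(L_i)\Big\rangle,\qquad \phi_k=\frac{P_k}{\{k\}},
$$
where $\kk=(k_1,\dots,k_r)$ is a tuple of positive integers and $\pi$ runs over the partitions of the set $\{1,\dots,r\}$. Both theorems come from the following description of their poles.

\begin{theorem}\label{theo:poles}
Let $m\geq2$, $\eta=(-1)^{m-1}$, and let $\xi\in\C$ be such that $\xi^2$ has order $m$.
\begin{enumerate}
\item $F_\kk(L)$ belongs to $\Z[z^2,a^{\pm1}][\{k\}^{-2};\,k\geq 1]$ and has at most double poles at $q=\pm1$.
\item If some $k_i$ is not divisible by $m$, then $F_\kk(L)$ has no pole at $q=\xi$.
\item $F_{m\kk}(L)-\eta^{\sum k_iw_i}\,m^{r-1}\,\psi_mF_\kk(L)$ has no pole at $q=\xi$.
\end{enumerate}
\end{theorem}

Deducing integrality from a study of poles is the strategy of Konishi \cite{KONISHI} for toric threefolds and of \cite{LP}, where a bound of type (1) is established. The difficult point is (3). We first prove it for $\kk=(1,\dots,1)$, by showing that its defect obeys a linear skein relation at mixed crossings, and that an invariant with this property is determined by its values on two-strand torus knots. In this way we never have to change a self-crossing of a colored component. The skein relation is extracted from the pentagon identity of Hu \cite{HU}. The product law of the M\"obius algebra then gives the case of an arbitrary $\kk$. One can view (3) as a second order HOMFLYPT analogue of the Chebyshev threading of Bonahon and Wong \cite{BW}.

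In section \ref{sect:composite} we also obtain, for all framings, the HOMFLYPT half of a conjecture of Mari\~no \cite{MARINO}. We do not treat its other half, which involves the Kauffman polynomial.

\section{Ties}

\subsection{Reminder on skein theory}\label{sect:reminder}

Let $\K=\C(q)[a^{\pm1}]$. For an oriented $3$-manifold $M$, we denote by $\Sk(M)$ the $\K$-module spanned by the framed oriented links in $M$, subject to the three relations of the introduction. Thus $\Sk(S^3)=\K$, and $z^N\langle L\rangle\in\Z[z^2,a^{\pm1}]$ for every link $L\subset S^3$ with $N$ components. If $b$ is a skein element of the solid torus and $\gamma$ is a framed knot, then $b(\gamma)$ is the copy of $b$ in a tubular neighborhood of $\gamma$. For $k\geq1$ and $l\neq 0$ coprime, $C_{k,l}$ is the torus curve running $k$ times along the core of the solid torus and $l$ times around it, with the framing given by the torus. We use four known facts.

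\begin{itemize}
\item[(S1)] (\cite{LUKAC,MM}) The closed braids in the solid torus span a commutative algebra, isomorphic to the algebra of symmetric functions over $\K$ through $Q_\la\mapsto s_\la$. Each $Q_\la$ is a combination of closed braids with coefficients in $\Z[q^{\pm1}][\{k\}^{-1};\,k\geq1]$. Evaluation on the unknot with zero framing is the algebra morphism $P_k\mapsto(a^k-a^{-k})/\{k\}$.
\item[(S2)] (\cite{MORTONP}, see also \cite{MS}) Let $e$ be an arc crossing an annulus. Then $P_k$ placed above $e$, minus $P_k$ placed below $e$, equals $\pm\{k\}e_k$. Here $e_k$ is the embedded arc with the same ends which winds $k$ times along the core, and the sign is that of the crossing when the core is above $e$.
\item[(S3)] (\cite{MORTONM,LUKAC}) A loop with zero framing encircling $j$ parallel strands defines a central element of the Hecke algebra of $\mathfrak S_j$. For one orientation of the loop, its eigenvalues are $\delta+az\sum_{x\in\la}q^{2c(x)}$, where $|\la|=j$ and $c(x)$ is the content of the box $x$. For the other orientation, $a$ and $q$ are inverted.
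\item[(S4)] (\cite{RJ,MM}) We have $P_n(C_{k,l})=\tau^{l/k}(P_{nk})$, where $\tau$ multiplies $Q_\la$ by $a^{|\la|}\prod_{x\in\la}q^{2c(x)}$.
\end{itemize}

Recall the classical identities $p_M=\sum_i(-1)^is_{(M-i,1^i)}$ and
$$
(t-t^{-1})\sum_{i=0}^{M-1}(-1)^it^{M-1-2i}s_{(M-i,1^i)}=[u^M]\exp\sum_{j\geq1}\frac{t^j-t^{-j}}{j}\,p_ju^j,
$$
where $[u^M]$ extracts the coefficient of $u^M$. With $M=nk$ and $t=q^{nl}$, they turn (S4) into
\begin{equation}\label{eq:torus}
P_n(C_{k,l})=\frac{a^{nl}}{\{nl\}}\,[u^{nk}]\exp\sum_{j\geq1}\frac{\{jnl\}}{j}\,P_ju^j.
\end{equation}
Set $C_k=C_{k,1}$. Taking $n=l=1$ and passing to logarithms, we get
\begin{equation}\label{eq:newton}
\{k\}^2\phi_k=\{k\}P_k=N_k(zC_1,\dots,zC_k),\qquad N_k=k\,[u^k]\log\Big(1+a^{-1}\sum_{j\geq1}y_ju^j\Big).
\end{equation}
The polynomial $N_k(y_1,\dots,y_k)$ has coefficients in $\Z[a^{-1}]$, and is homogeneous of weight $k$ when $y_j$ has weight $j$. Note that $zC_j=z^2\phi_1(C_j)$.

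\subsection{The M\"obius algebra and connected evaluations}

Let $I$ be a nonempty finite set and $\Pi$ the lattice of its partitions, with largest element $\hat1=\{I\}$. The M\"obius algebra $\K\Pi$ has a basis $(e_\pi)$ with $e_\pi e_\rho=e_{\pi\vee\rho}$. As in \cite[\S 2.1]{MARIN}, it also has a basis of orthogonal idempotents $(\eps_\pi)$, determined by $e_\pi=\sum_{\rho\geq\pi}\eps_\rho$.

A \emph{family} $b=(b_i)_{i\in I}$ consists of elements $b_i\in\Sk(M_i)$, where the $M_i$ are pairwise disjoint submanifolds of $S^3$. For $B\subset I$ we denote by $b_B$ the corresponding subfamily and by $\langle b_B\rangle\in\K$ the evaluation of its union. We set
$$
\Theta(b)=\sum_{\pi\in\Pi}\Big(\prod_{B\in\pi}\langle b_B\rangle\Big)\eps_\pi\in\K\Pi,
$$
and let $\kappa(b)$ be the coefficient of $e_{\hat1}$ in $\Theta(b)$. It is multilinear in the $b_i$. By M\"obius inversion, $F_\kk(L)=\kappa(\phi_{k_1}(L_1),\dots,\phi_{k_r}(L_r))$. The coordinates of $\Theta$ are products of invariants of sublinks, as are the terms in the known formulas for invariants coming from Yokonuma-Hecke algebras \cite{PW}. The first three statements below are the usual rules for cumulants \cite{LS}.

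\begin{proposition}\label{prop:mobius}
Let $b$ be a family.
\begin{enumerate}
\item $\Theta(b)=\sum_\pi\big(\prod_{B\in\pi}\kappa(b_B)\big)e_\pi$. In particular $\langle b_I\rangle=\sum_\pi\prod_{B\in\pi}\kappa(b_B)$.
\item If a sphere separates $b$ into two nonempty subfamilies, then $\kappa(b)=0$.
\item For $\rho\in\Pi$, let $b/\rho$ be the family obtained by merging the members of each block of $\rho$. Then $\kappa(b/\rho)=\sum_{\pi\vee\rho=\hat1}\prod_{B\in\pi}\kappa(b_B)$.
\item Let $b^+$ and $b^-$ differ by pushing $M_i$ through $M_j$, with $i\neq j$, inside a submanifold $M$ which contains both and is disjoint from the other members. Then $\kappa(b^+)-\kappa(b^-)$ is the value of $\kappa$ on the family in which these two members are replaced by the single member $b_i^+b_j^+-b_i^-b_j^-\in\Sk(M)$.
\end{enumerate}
\end{proposition}

\begin{proof}
The interval below $\pi$ is the product of the partition lattices of the blocks of $\pi$, so (1) follows from M\"obius inversion. In (2), let $\rho$ be the partition with two blocks given by the sphere. Comparing coordinates on the $\eps_\pi$, we see that $\Theta(b)$ is the product of the elements $\Theta$ of the two subfamilies. Hence it lies in the span of the $e_\pi$ with $\pi\leq\rho$.

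The algebra $e_\rho\K\Pi$ is the M\"obius algebra attached to the set of blocks of $\rho$, and under this identification $e_\rho\Theta(b)=\Theta(b/\rho)$. Together with (1) this gives (3). In (4), let $\rho$ be the partition whose only nontrivial block is $\{i,j\}$. We have $\langle b_B^+\rangle=\langle b_B^-\rangle$ unless $B$ contains both $i$ and $j$. Therefore $\Theta(b^+)-\Theta(b^-)$ is fixed by multiplication by $e_\rho$, and so is equal to $\Theta(b^+/\rho)-\Theta(b^-/\rho)$.
\end{proof}

\subsection{First bounds on the poles}\label{sect:bounds}

We write $F^{(m)}=F_{(m,\dots,m)}$ and $F=F^{(1)}$. By proposition \ref{prop:mobius}, $F$ vanishes on split links, and at a mixed crossing
\begin{equation}\label{eq:mixed1}
F(L_+)-F(L_-)=F(L_0).
\end{equation}
A link with several components can be split by changing mixed crossings, and $L_0$ has one component fewer than $L_\pm$. By induction, $F(L)$ is therefore an integer combination of values of $F$ on knots, whence
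\begin{equation}\label{eq:double}
z^2F(L)\in\Z[z^2,a^{\pm1}].
\end{equation}

Now expand each $\phi_{k_i}(L_i)$ by \eqref{eq:newton}. A choice of one monomial in each $N_{k_i}$ gives a coefficient $c_{L'}\in\Z[a^{-1}]$ and a satellite $L'$ of $L$, whose components are curves $C_j(L_i)$. Let $N$ be the number of these components, and $\rho$ their partition into $r$ blocks according to $i$. By proposition \ref{prop:mobius} (3),
\begin{equation}\label{eq:expand}
F_\kk(L)=\sum_{L'}\frac{c_{L'}\,z^{2N}}{\prod_i\{k_i\}^2}\sum_{\pi\vee\rho=\hat1}\ \prod_{B\in\pi}F(L'_B).
\end{equation}
The condition $\pi\vee\rho=\hat1$ says that the bipartite graph with $N$ edges on the blocks of $\pi$ and of $\rho$ is connected. Hence
\begin{equation}\label{eq:tree}
|\pi|\leq N-r+1.
\end{equation}
Each term of \eqref{eq:expand} thus has a pole of order at most $2r-2N+2|\pi|\leq2$ at $q=\pm1$. Together with \eqref{eq:double}, this proves theorem \ref{theo:poles} (1).

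From now on we fix $m$, $\eta$ and $\xi$ as in theorem \ref{theo:poles}. Note that $\xi^{m(m-1)}=\eta$. Let $\OO\subset\K$ be the subring of elements without pole at $q=\xi$. The element $\{k\}$ is a unit of $\OO$ if $m\nmid k$, and a unit times $\{m\}$ otherwise. In any $\Sk(M)$ we denote by $\RR$ the $\OO$-span of the links, we call its elements \emph{regular}, and we write $b\equiv b'$ if $b-b'\in\RR$. Since $z$ is a unit, $\RR=\OO$ for $M=S^3$. By \eqref{eq:newton}, $\{k\}P_k$ is always regular, and $\phi_k$ is regular if $m\nmid k$. Theorem \ref{theo:poles} (2) is then a special case of the following lemma.

\begin{lemma}\label{lem:regular}
Assume that every member of the family $b$ is either regular or of the form $\phi_k(\gamma)$, and that at least one is regular. Then $\kappa(b)\in\OO$.
\end{lemma}

\begin{proof}
By multilinearity we may assume that the regular members are links. We use induction on the number of the other members, the claim being clear if there are none. Otherwise, we can separate the links from the curves $\gamma$ by a sphere, by changing crossings between a strand of one of the links and one of these curves. The resulting family has $\kappa=0$. By (S2) and proposition \ref{prop:mobius} (4), each change modifies $\kappa$, up to sign, by its value on a family in which a link and a member $\phi_k(\gamma)$ are replaced by a single link. This value lies in $\OO$ by induction.
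\end{proof}

\section{Local congruences}

\subsection{The solid torus}

Let $\Psi$ be the ring endomorphism of the algebra of (S1) which extends $\psi_m:\K\to\K$ and maps $P_i$ to $P_{mi}$. Thus $\Psi(\phi_i)=\phi_{mi}$.

\begin{lemma}\label{lem:solid}
We have $\phi_m(C_{k,l})\equiv\eta^{kl}\,\Psi(\phi_1(C_{k,l}))$.
\end{lemma}

\begin{proof}
Put $t_j=\{jml\}P_j/j$. By \eqref{eq:torus},
$$
\phi_m(C_{k,l})=\frac{a^{ml}}{\{m\}\{ml\}}\,[u^{mk}]\exp\sum_jt_ju^j,
$$
so we only need the coefficient of $u^{mk}$ modulo $\{m\}^2\RR$. All the $t_j$ belong to the ring $\RR$, and $t_j\in\{m\}\RR$ if $m\nmid j$. A monomial of weight $mk$ which contains one such factor contains at least two, and can be discarded. For $j=mi$ we have
$$
t_{mi}=h(q^{iml})\,\Psi\Big(\frac{\{il\}}{i}P_i\Big),\qquad h(y)=\frac{y^m-y^{-m}}{m(y-y^{-1})},
$$
and the second factor is regular. The Laurent polynomial $h$ is invariant under $y\mapsto y^{-1}$. Its derivative therefore vanishes at $y=\pm1$, where $h(y)=y^{m-1}$. Hence $h(q^{iml})-\eta^{il}\in\{m\}^2\OO$. We conclude by comparing with \eqref{eq:torus} for $n=1$.
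\end{proof}

\subsection{The punctured torus}

In $T=\R^2/\Z^2$, let $o=(0,0)$ and $p=(c,-c)$ with $c=1/10$. Let $\Sigma$ be the complement of the segment $[o,p]$. It is a punctured torus, and it contains the closed curves
$$
\alpha:\ y=c,\qquad\beta:\ x=-c,\qquad\gamma:\ y=x+c,
$$
oriented by $(1,0)$, $(0,1)$, $(1,1)$ and framed by the surface. The module $\Sk(\Sigma\times[0,1])$ is an algebra, $bb'$ being $b$ placed above $b'$. It is graded by $H_1(\Sigma)=\Z^2$, and $[\alpha,\beta]=z\gamma$. Let $\mathcal S$ be the subalgebra generated by the $P_k(\alpha)$, $P_k(\beta)$ and $P_k(\gamma)$. It is $\N^2$-graded. In its completion we set, for $\omega\in\{\alpha,\beta,\gamma\}$,
$$
D_\omega=\exp\sum_{k\geq1}\frac{(-1)^{k-1}}{k}\,\phi_k(\omega).
$$
The next identity was conjectured in \cite{HSZ} and proved by Hu \cite{HU}. Since its signs matter to us, we include a proof in our conventions.

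\begin{proposition}\label{prop:pentagon}
We have $D_\alpha D_\beta=D_\beta D_\gamma D_\alpha$.
\end{proposition}

\begin{proof}
Let $\mathcal A$ be the skein algebra of tangles in $(T\setminus\{p\})\times[0,1]$ with one open strand, going from $(o,1)$ to $(o,0)$. Adding a vertical strand defines a morphism $\mathcal S\to\mathcal A$. A loop based at $o$ defines a steadily descending strand, which we frame by the constant vector $(1,-1)$. This gives a morphism $\pi_1(T\setminus\{p\},o)\to\mathcal A^\times$. Let $X$ and $Y$ be the images of the horizontal and vertical loops. The image of the diagonal loop is $XY$. Along paths whose directions stay in the positive quadrant, the constant framing agrees with the surface framing. Hence (S2) gives
\begin{align*}
[\phi_k(\alpha),X]&=0, & [\phi_k(\beta),X]&=-XY^k, & [\phi_k(\gamma),X]&=-X(XY)^k,\\
[\phi_k(\alpha),Y]&=X^kY, & [\phi_k(\beta),Y]&=0, & [\phi_k(\gamma),Y]&=(XY)^kY.
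\end{align*}
In particular $\phi_k(\gamma)$ commutes with $XY$. In the completion of the $\N^2$-graded algebra generated by $\mathcal S$, $X$ and $Y$, the conjugation $T_\omega$ by $D_\omega$ thus maps $(X,Y)$ to
$$
\big(X,\,(1+X)Y\big),\qquad\big(X(1+Y)^{-1},\,Y\big),\qquad\big(X(1+XY)^{-1},\,(1+XY)Y\big)
$$
for $\omega=\alpha,\beta,\gamma$ respectively. Substituting, we find that $T_\alpha T_\beta$ and $T_\beta T_\gamma T_\alpha$ both map $X$ to $X(1+Y+XY)^{-1}$ and $Y$ to $Y+XY$. Therefore every homogeneous component $u\in\mathcal S$ of $(D_\alpha D_\beta)^{-1}D_\beta D_\gamma D_\alpha$ commutes with $X$ and $Y$ in $\mathcal A$. It remains to show that $u=0$ if its degree $(i,j)$ is nonzero.

Assume $j>0$. Close the open strand in the equality $XuX^{-1}=u$ by a vertical arc near $p$. We get $\mu(u)=\delta u$, where the operator $\mu$ adds a loop with zero framing around the disc $\ell\times[0,1]$, and $\ell$ is a proper arc of $\Sigma$ parallel to $\alpha$. Now $u$ is a combination of links meeting this disc in exactly $j$ points, all in the same direction. By (S3) it is killed by a product of operators $\mu-\delta-\theta_\la$, where $\theta_\la=\pm a^{\pm1}z\sum_{x\in\la}q^{\pm2c(x)}$ is a unit of $\K$. So $u=0$. If $i>0$, the same argument applies with $Y$ instead of $X$.
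\end{proof}

\begin{corollary}\label{cor:bracket}
We have $[\phi_m(\alpha),\phi_m(\beta)]\equiv\eta\,m\,\phi_m(\gamma)$.
\end{corollary}

\begin{proof}
Let $\mathfrak g\subset\mathcal S$ be the Lie algebra over $\Q$ generated by the $\phi_k(\omega)$. Pulling $\phi_k(\omega)$ through a link one crossing at a time, we get from (S2) that $[\phi_k(\omega),\RR]\subset\RR$. Thus $\mathfrak g\cap\RR$ is a graded ideal of $\mathfrak g$, and it contains the $\phi_k(\omega)$ with $m\nmid k$. By the Baker-Campbell-Hausdorff formula, the logarithm of the identity of proposition \ref{prop:pentagon} is an identity in the completion of $\mathfrak g$. Put $d_\omega=\eta\phi_m(\omega)/m$. Modulo $\mathfrak g\cap\RR$, the component of degree $(m,m)$ of this identity reads $\frac12[d_\alpha,d_\beta]=d_\gamma+\frac12[d_\beta,d_\alpha]$, which is the claim.
\end{proof}

\section{Poles at roots of unity}

\subsection{Invariants with a skein relation at mixed crossings}

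Let $\sigma$ be the generator of the braid group on two strands, and $K_n$ the closure of $\sigma^n$.

\begin{proposition}\label{prop:rigid}
Let $A$ be an abelian group with an automorphism $\theta$, and $E$ an $A$-valued isotopy invariant of nonempty framed oriented links in $S^3$. Assume that
\begin{itemize}
\item[(a)] $E(L_+)-E(L_-)=E(L_0)$ at every mixed crossing,
\item[(b)] $E$ vanishes on split links,
\item[(c)] adding a positive curl to a knot changes $E$ by $\theta$,
\item[(d)] $E(K_n)=0$ for all odd $n\in\Z$.
\end{itemize}
Then $E=0$.
\end{proposition}

\begin{proof}
A \emph{band} $b$ for a link $L$ is a ball, identified with a standard one, in which $L$ is the trivial braid on two strands. Let $\partial_bL$ be the formal difference of the links obtained by inserting $\sigma$ and $\sigma^{-1}$ in $b$. We extend invariants linearly. Any two points of $L$ are joined by a band, and a band can be shrunk to a thin neighborhood of an arc. So finitely many bands can always be assumed disjoint, and then the $\partial_b$ commute. Inserting a crossing in $b$ merges two components if $b$ joins different components, and splits a component otherwise.

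Call a knot invariant $G$ \emph{balanced} if it satisfies (c), and if $G(\partial_bL)=G(\partial_{b'}L)$ whenever $L$ has two components and both $b$ and $b'$ join them. The restriction of $E$ to knots is balanced. Indeed, both inserted crossings are mixed in the four links of $\partial_b\partial_{b'}L$, so by (a) we have $E(\partial_bL)=E(\partial_b\partial_{b'}L)=E(\partial_{b'}L)$.

Let $G$ be balanced. We extend it to links by $\tilde G(L)=G(\partial_SL)$, where $S$ is a set of bands forming a spanning tree on the set of components and $\partial_S=\prod_{b\in S}\partial_b$. This does not depend on $S$. Indeed, two spanning trees are related by successive exchanges of a band $b$ for a band $b'$ joining the two parts of $S\setminus\{b\}$. The links in $\partial_{S\setminus\{b\}}L$ then have two components, joined by both $b$ and $b'$.

Next, for a knot $K$ and a band $b$ on it, set $G'(K)=\tilde G(\partial_bK)$. If the ends of two bands $b$ and $b'$ alternate along $K$, then
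$$
\tilde G(\partial_bK)=G(\partial_{b'}\partial_bK)=\tilde G(\partial_{b'}K).
$$
If they do not, there is a third band whose ends alternate with those of both. So $G'$ is a well-defined knot invariant. It is balanced, as one sees by choosing an alternating pair $b,b'$ inside a small ball away from the curl or the bands under consideration.

We claim that
\begin{equation}\label{eq:hierarchy}
\tilde G(L_+)-\tilde G(L_-)=\begin{cases}\tilde G(L_0)&\text{at a self-crossing,}\\ \widetilde{G'}(L_0)&\text{at a mixed crossing.}\end{cases}
\end{equation}
Write $L_+-L_-=\partial_bL_0$. In the first case $b$ joins two components of $L_0$, and it suffices to include it in a spanning tree. In the second case both ends of $b$ lie on one component. Choose a band $b'$ on this component with ends alternating with those of $b$, and a spanning tree $S$ for $L_0$. Then $S\cup\{b'\}$ is a spanning tree for $L_\pm$, and the ends of $b$ and $b'$ still alternate on the knots of $\partial_SL_0$. Hence the left-hand side is $G(\partial_{b'}\partial_b\partial_SL_0)=G'(\partial_SL_0)$, as claimed.

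Now let $G_0$ be the restriction of $E$ to knots, and $G_{j+1}=G_j'$. Suppose that $G_j(K_n)=0$ for all odd $n$, which holds for $j=0$. The first case of \eqref{eq:hierarchy} gives $\tilde G_j(K_n)=0$ for all even $n$, and then the second gives $G_{j+1}(K_n)=0$ for all odd $n$. Thus every $G_j$ vanishes on $K_1$, hence on all framed unknots. Applying \eqref{eq:hierarchy} to a curl shows that adding a split unknot changes $\tilde G_j$ by $\theta-\theta^{-1}$. So every $\tilde G_j$ vanishes on all framed unlinks. Any diagram becomes a diagram of an unlink after crossing changes. By \eqref{eq:hierarchy} and induction on the number of crossings, simultaneously for all $j$, we get $\tilde G_j=0$.

In particular $E$ vanishes on knots. By (a), (b) and induction on the number of components, it vanishes on all links.
\end{proof}

\subsection{Proof of the congruence for equal colors}

For a link $L$ with $r$ components, let $E(L)\in\K/\OO$ be the class of
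$$
\eta^{w(L)}m^{1-r}F^{(m)}(L)-\psi_mF(L).
$$
We check the assumptions of proposition \ref{prop:rigid}, with $\theta$ the multiplication by $a^m$.

Consider a mixed crossing between $L_i$ and $L_j$. Plumbing the framing annuli of these two components at the crossing gives an oriented embedding of $\Sigma\times[0,1]$ in the complement of the other components. Under it, $L_+$, $L_-$ and $L_0$ correspond to $\alpha\beta$, $\beta\alpha$ and $\gamma$. By proposition \ref{prop:mobius} (4), corollary \ref{cor:bracket} and lemma \ref{lem:regular},
$$
F^{(m)}(L_+)-F^{(m)}(L_-)\equiv\eta\,m\,F^{(m)}(L_0).
$$
The link $L_0$ has one component fewer than $L_\pm$. Moreover $w$ is congruent to the writhe modulo $2$, so $w(L_0)$ and $w(L_\pm)$ have opposite parities. Together with \eqref{eq:mixed1} this gives (a).

Condition (b) is proposition \ref{prop:mobius} (2). Lemma \ref{lem:solid} for $k=l=1$ reads $\phi_m(C_{1,1})\equiv\eta a^m\phi_m$, which gives (c). Finally, evaluate lemma \ref{lem:solid} for $(k,l)=(2,n)$ on the unknot with zero framing. By (S1) this evaluation intertwines $\Psi$ and $\psi_m$. So $E$ vanishes on the $(2,n)$ torus knot with self-linking number $2n$, and (d) follows from (c).

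Therefore $E=0$. This proves the following.

\begin{proposition}\label{prop:equal}
For every framed oriented link $L$ with $r$ components,
$$
F^{(m)}(L)\equiv\eta^{w(L)}m^{r-1}\psi_mF(L).
$$
In particular, by \eqref{eq:double}, both sides belong to $\{m\}^{-2}\OO$.
\end{proposition}

\subsection{Arbitrary colors}

By lemma \ref{lem:solid}, $\Psi(zC_j)$ is congruent to the regular element $\eta^j\{m\}^2\phi_m(C_j)$ modulo $\{m\}^2\RR$. Applying $\Psi$ to \eqref{eq:newton} and using the homogeneity of $N_k$, we get
$$
\phi_{mk}\equiv\frac{\eta^k}{\{mk\}^2}\,(\psi_mN_k)\big(\{m\}^2\phi_m(C_1),\dots,\{m\}^2\phi_m(C_k)\big).
$$
By lemma \ref{lem:regular} and multilinearity, we can use the right-hand side as the color of each $L_i$ without changing $F_{m\kk}(L)$ modulo $\OO$. With the notation of \eqref{eq:expand}, proposition \ref{prop:mobius} (3) then gives
\begin{equation}\label{eq:expandm}
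F_{m\kk}(L)\equiv\eta^{\sum k_i}\sum_{L'}\frac{\psi_m(c_{L'})\,\{m\}^{2N}}{\prod_i\{mk_i\}^2}\sum_{\pi\vee\rho=\hat1}\ \prod_{B\in\pi}F^{(m)}(L'_B).
\end{equation}
The fraction lies in $\{m\}^{2(N-r)}\OO$, we have $N-r\geq|\pi|-1$ by \eqref{eq:tree}, and each of the $|\pi|$ factors lies in $\{m\}^{-2}\OO$. Consequently, changing one factor by an element of $\OO$ changes the term by an element of $\OO$. By proposition \ref{prop:equal}, we may therefore replace the product by
$$
\eta^{w(L')}\,m^{N-|\pi|}\prod_{B\in\pi}\psi_mF(L'_B).
$$
The terms with $|\pi|<N-r+1$ lie in $\OO$, and in the others $N-|\pi|=r-1$. So $m^{N-|\pi|}$ may be replaced by $m^{r-1}$ in all terms. Finally, $C_j(L_i)$ has self-linking number $j^2w_i+j$, so that $w(L')$ has the parity of $\sum k_i(w_i+1)$. Comparing \eqref{eq:expandm} with the image of \eqref{eq:expand} under $\psi_m$, we obtain
$$
F_{m\kk}(L)\equiv\eta^{\sum k_iw_i}\,m^{r-1}\,\psi_mF_\kk(L).
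$$
This completes the proof of theorem \ref{theo:poles}.

\section{Main applications}

\subsection{The congruence skein relations}

We prove theorem \ref{theo:clpz}. Since $\Phi_m$ is monic with simple roots, an element of $\Z[q^{\pm1},a^{\pm1}]$ is divisible by $\Phi_m^n$ as soon as it lies in $\{m\}^n\OO$ for every choice of $\xi$. By proposition \ref{prop:mobius} (1),
$$
\check Z_m(L)=\sum_\pi\prod_{B\in\pi}\{m\}^{2|B|}F^{(m)}(L_B),\qquad
\psi_m\check Z_1(L)=\sum_\pi\prod_{B\in\pi}\{m\}^{2|B|}\psi_mF(L_B).
$$
By proposition \ref{prop:equal}, the factor attached to $B$ lies in $\{m\}^{2|B|-2}\OO$. Modulo $\{m\}^2\OO$ only the partition into singletons contributes, and the same proposition gives (1). At a self-crossing we have $\check Z_1(L_+)-\check Z_1(L_-)=\check Z_1(L_0)$, and $w(L_0)$ and $w(L_\pm)$ have opposite parities. So (2) follows from (1).

At a mixed crossing, multiply the congruence of corollary \ref{cor:bracket} by $\{m\}^4$, and color the other components by the regular element $\{m\}P_m$. This gives (3) modulo $\Phi_m^4$. As $z$ is prime to $\Phi_m$, it remains to see that both sides of (3) are divisible by $z^2$. This is clear for the right-hand side. By \eqref{eq:newton}, the left-hand side is a $\Z[a^{-1}]$-combination of differences $\check Z_1(L')-\check Z_1(L'')$, where $L'$ and $L''$ are related by changes of mixed crossings. Each such change modifies $\check Z_1$ by $\pm z^2$ times its value on the smoothed link. This proves (3).

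\subsection{The integrality theorem}

We prove theorem \ref{theo:lmov}. Let $\hat Z$ be the image of $Z_L$ under $p_k(\xx^i)\mapsto p_k(\xx^i)/\{k\}$. This substitution commutes with the $\psi_d$, so $g=g_L$ is determined by
\begin{equation}\label{eq:Log}
\log\hat Z=\sum_{d\geq1}\frac1d\,\psi_d(g).
\end{equation}
We have to show that the coefficients of $z^2g$ on products of Schur functions lie in $\Z[z^2,a^{\pm1}]$. By the Cauchy identity,
$$
\hat Z=\Big\langle\prod_{i=1}^r\exp\sum_{k\geq1}\frac{(-1)^{kw_i}}{k}\,p_k(\xx^i)\,\phi_k(L_i)\Big\rangle.
$$
Proposition \ref{prop:mobius} (1) and the exponential formula yield
\begin{equation}\label{eq:cumulant}
\log\hat Z=\sum_{n\geq1}\frac1{n!}\sum_{\mathbf i,\,\kk}F_\kk(L^{\mathbf i})\prod_{j=1}^n\frac{(-1)^{k_jw_{i_j}}}{k_j}\,p_{k_j}(\xx^{i_j}),
\end{equation}
where $\mathbf i\in\{1,\dots,r\}^n$, $\kk\in\Z_{>0}^n$, and $L^{\mathbf i}$ consists of disjoint parallel copies of $L_{i_1},\dots,L_{i_n}$.

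The ring $\Q[z^2,a^{\pm1}][\{k\}^{-2};\,k\geq1]$ is stable under the $\psi_d$, and so is the property of having at most double poles at $q=\pm1$. By theorem \ref{theo:poles} (1), \eqref{eq:Log} and induction on the degree, the coefficients of $g$ belong to this ring and have at most double poles at $q=\pm1$.

Now fix $m\geq2$ and $\xi$. By theorem \ref{theo:poles} (2), only the tuples of the form $m\kk$ contribute to \eqref{eq:cumulant} modulo $\OO$. We apply part (3) to them. Since $(-1)^m\eta=-1$, we get, coefficient by coefficient,
\begin{equation}\label{eq:frob}
\log\hat Z\equiv\frac1m\,\psi_m(\log\hat Z)=\sum_{m\mid d}\frac1d\,\psi_d(g).
\end{equation}
We deduce by induction on the degree that $g$ has no pole in $\C^\times\setminus\{\pm1\}$. Indeed, by \eqref{eq:Log} and \eqref{eq:frob}, $g$ is congruent to $-\sum\psi_d(g)/d$, where the sum is over the $d\geq2$ not divisible by $m$. In a given degree, such a $\psi_d(g)$ only involves terms of $g$ of smaller degree. By induction its nonzero poles satisfy $q^{2d}=1$, and so are different from $\xi$.

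The coefficients of $z^2g$ are therefore Laurent polynomials in $q$ and $a$, which belong to $\Q(z^2)[a^{\pm1}]$. It remains to see that they are integral. We expand in Laurent series at $q=0$, and keep an arbitrary finite number of variables in each $\xx^i$. By (S1), the coefficients of $Z_L$ lie in $\Z[a^{\pm1}]((q))$. Since $1/\{k\}=-\sum_{j\geq0}q^{(2j+1)k}$, the substitution defining $\hat Z$ maps $s_\la$ to $(-1)^{|\la|}$ times the Schur function of the conjugate partition, evaluated at the monomials $q^{2j+1}x$. So the coefficients of $\hat Z$ also lie in $\Z[a^{\pm1}]((q))$. Working degree by degree in the variables $\xx$, we can write
$$
\hat Z=\prod_{i,j,\,\mathbf d\neq0}\big(1-q^ia^j\xx^{\mathbf d}\big)^{-n_{i,j,\mathbf d}}
$$
with integer exponents, and then $g=\sum n_{i,j,\mathbf d}\,q^ia^j\xx^{\mathbf d}$ by \eqref{eq:Log}. The Schur functions form a $\Z$-basis of the ring of symmetric functions. Hence the Schur coefficients of $z^2g$ lie in
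$$
\Z[q^{\pm1},a^{\pm1}]\cap\Q(z^2)[a^{\pm1}]=\Z[z^2,a^{\pm1}],
$$
and theorem \ref{theo:lmov} is proved.

As an example, for the unknot with framing $1$, formulas \eqref{eq:torus} and \eqref{eq:mixed1} give
$$
z^2g=(a-a^{-1})\big(-a\,s_{(1)}+a^3s_{(2)}\big)+\text{terms of degree at least }3.
$$
Without the sign in the definition of $Z_L$, a pole at $q^2=-1$ would remain in degree $2$.

\subsection{Composite colors}\label{sect:composite}

Let $Q_\mu^*$ denote $Q_\mu$ with the opposite orientation. The composite colors $Q_{\la,\mu}$ (see \cite{KOIKE,HM}) are characterized by
$$
\sum_{\la,\mu}Q_{\la,\mu}\,s_\la(\xx)s_\mu(\yy)=\prod_{i,j}(1-x_iy_j)\sum_{\la,\mu}Q_\la Q_\mu^*\,s_\la(\xx)s_\mu(\yy).
$$
Let $Z_L^c$ be the evaluation of $L$ with $L_i$ colored by $\sum_{\la,\mu}(-1)^{w_i(|\la|+|\mu|)}Q_{\la,\mu}\,s_\la(\xx^i)s_\mu(\xx^i)$. Define $\hat h_{\la^1,\dots,\la^r}$ from $Z_L^c$ in the way that $\hat f_{\la^1,\dots,\la^r}$ was defined from $Z_L$. The following is the HOMFLYPT part of the conjecture of \cite{MARINO}, with arbitrary framings.

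\begin{corollary}
We have $\hat h_{\la^1,\dots,\la^r}\in z^{r-2}\,\Z[z^2,a^{\pm1}]$.
\end{corollary}

\begin{proof}
Let $\tilde L$ be obtained by adding to each $L_i$ a parallel copy with the opposite orientation. This copy also has self-linking number $w_i$. The analogue of $g_L$ for $Z_L^c$ is
$$
g_{\tilde L}(\xx^1,\xx^1,\dots,\xx^r,\xx^r)-z^{-2}\sum_ip_1(\xx^i)^2,
$$
so the claim follows from theorem \ref{theo:lmov} applied to $\tilde L$.
\end{proof}

\end{document}
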